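\documentclass[12pt,a4paper]{article}

\usepackage[english]{babel}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\R}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\SU}{\mathrm{SU}}
\newcommand{\Ric}{\mathrm{Ric}}
\newcommand{\Pd}{(\mathrm{P}_{\delta})}
\DeclareMathOperator{\inj}{inj}
\DeclareMathOperator{\Fill}{Fill}
\DeclareMathOperator{\artanh}{artanh}

\theoremstyle{definition}
\newtheorem{Def}{Definition}
\newtheorem{Remark}{Remark}

\theoremstyle{plain}
\newtheorem{Corollary}{Corollary}
\newtheorem{Lemma}{Lemma}
\newtheorem{Theorem}{Theorem}
\newtheorem{Proposition}{Proposition}

\title{Distance to the cut locus of a positively curved manifold in the PIC1 case}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We consider a closed simply connected Riemannian manifold of any dimension $n \geqslant 3$ with sectional curvature at most $1$ and with curvature at least $\delta > 0$ in the PIC1 sense (for example, with curvature operator at least $\delta$). We prove that its injectivity radius is at least $4\pi\sqrt{\delta}/(1+3\sqrt{\delta})$. This estimate holds for all $\delta$ and does not depend on the dimension. It is an equality for the round sphere, and in every odd dimension it is asymptotically attained by the Berger spheres as $\delta \rightarrow 0$. Also we show that the axisymmetric left invariant metrics on $\SO_3$ have asymptotically the least injectivity radius among all metrics on $\SO_3$ with the same curvature bounds.
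\end{abstract}

\section{\label{section-introduction}Introduction}

Let $M$ be a closed simply connected Riemannian manifold of dimension $n$ with sectional curvature $K \leqslant 1$. Its injectivity radius $\inj M$ is the least distance from a point to its cut locus. A geodesic has no conjugate points before the time $\pi$, but it can lose global optimality much earlier.

The basic examples are the Berger spheres. Their cut loci in dimension three were found by T.~Sakai~\cite{sakai-cut}. A.~V.~Podobryaev and Yu.~L.~Sachkov~\cite{podobryaev-sachkov} completed the description for all axisymmetric left invariant metrics on $\SU_2$ and $\SO_3$. The Berger sphere with $\delta \leqslant K \leqslant 1$ has a closed geodesic of length $8\pi\sqrt{\delta}/(1+3\delta)$. It is natural to ask whether geodesics of a metric without symmetries can lose optimality much earlier than this.

Assume that $0 < \delta \leqslant K \leqslant 1$. W.~Klingenberg~\cite{klingenberg-even, klingenberg-odd} proved that $\inj M \geqslant \pi$ if $n$ is even or $\delta > \frac{1}{4}$. U.~Abresch and W.~T.~Meyer~\cite{abresch-meyer} extended this to $\delta$ slightly less than $\frac{1}{4}$. W.~Klingenberg and T.~Sakai~\cite{klingenberg-sakai} conjectured that for any $\delta$ there is a positive lower bound depending only on $\delta$ and the smooth manifold $M$. This was recently disproved on $S^2 \times S^3$ by M.~Alattar, D.~Corro and J.~Harvey~\cite{alattar-corro-harvey} and by J.~Ge, Z.~Jiang, C.~Qian and W.~Tuschmann~\cite{ge-jiang-qian-tuschmann}.

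Two positive results for small $\delta$ are the closest to our work. For $n = 3$, Yu.~D.~Burago and V.~A.~Toponogov~\cite{burago-toponogov} obtained a lower bound, exponentially small in $1/\delta$, from a lower bound of the Ricci curvature (see also~\cite{sakai-bt}). For finite $\pi_2(M)$, F.~Fang and X.~Rong~\cite{fang-rong} and A.~Petrunin and W.~Tuschmann~\cite{petrunin-tuschmann} proved that some bound $i_0(n, \delta) > 0$ exists. The second of these papers also needs only a lower bound of the Ricci curvature. Both use compactness, and give no value of $i_0$. As far as we know, in odd dimensions $n \geqslant 5$ no explicit estimate for small $\delta$ was known even for a pinched curvature operator.

We obtain such an estimate in all dimensions. We understand the lower curvature bound $\delta$ in the PIC1 sense, which is weaker than a bound of the curvature operator or of the complex sectional curvature. Let $\iota_n(\delta)$ be the infimum of the injectivity radii in this class. We prove that
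$$
\frac{4\pi\sqrt{\delta}}{1+3\sqrt{\delta}} \leqslant \iota_n(\delta) \quad \text{for all } n \geqslant 3,
\qquad
\iota_n(\delta) \leqslant \frac{4\pi\sqrt{\delta}}{1+3\delta} \quad \text{for odd } n.
$$
The second inequality comes from the Berger spheres. So in every odd dimension they are asymptotically extremal, and both the exponent $\frac{1}{2}$ and the constant $4\pi$ are optimal. By the counterexamples mentioned above, the PIC1 bound can not be replaced by the bound $K \geqslant \delta$.

As in~\cite{burago-toponogov}, we span a short closed geodesic by a minimal disk. However, we take the disk not in $M$ but in a warped product $M \times \R$ asymptotic to a cone over $M$, and we put the geodesic far from the neck of this space. First we show that the whole disk stays far from the neck. Here we use the holomorphic isotropic variations of M.~Micallef and J.~D.~Moore~\cite{micallef-moore}, with real boundary values as in A.~Fraser's paper~\cite{fraser-disks}. Secondly we compare the flux of the height function with the filling area of its level curves. This gives a differential inequality, and the estimate follows by integration.

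The first step is related to F.~Morgan's theorem on minimizing surfaces in cones~\cite{morgan} and to M.~Li's theorem on stable minimal planes~\cite{li}. Notice that positive isotropic curvature alone does not bound the radius of a stable disk, as was shown by T.-K.~A.~Chow and Y.~Wang~\cite{chow-wang}. Our argument also uses that the flux is bounded.

The curvature condition is defined in Section~\ref{section-problem}. In Section~\ref{section-plateau} we introduce the warped product and the minimal disk. The height of this disk is estimated in Section~\ref{section-height}, and the differential inequality is derived in Section~\ref{section-filling}. Section~\ref{section-main} contains the main theorem. In Sections~\ref{section-berger} and~\ref{section-so3} we compare it with the Berger spheres and with left invariant metrics on $\SO_3$.

\section{\label{section-problem}Curvature condition and statement of the problem}

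We extend the metric $(\cdot, \cdot)$ and the curvature tensor $R$ to complex vectors by complex linearity. The sign of $R$ is such that $R(X,Y,X,Y)$ is the sectional curvature for real orthonormal $X, Y$. Put $|Z|^2 = (Z, \bar Z)$ and $|Z \wedge W|^2 = |Z|^2 |W|^2 - |(Z, \bar W)|^2$. A complex subspace is \emph{isotropic} if $(\cdot, \cdot)$ vanishes on it. Let $R_1$ be the algebraic curvature tensor of constant curvature $1$.

\begin{Def}
Let $n \geqslant 3$ and $0 < \delta \leqslant 1$. A Riemannian $n$-manifold satisfies \emph{condition $\Pd$} if
$$
R(Z, W, \bar Z, \bar W) \geqslant \delta\, |Z \wedge W|^2
$$
for all complex tangent vectors $Z, W$ such that $(Z,Z)(W,W) = (Z,W)^2$.
\end{Def}

In the usual terminology this means that $R - \delta R_1$ is weakly PIC1, see~\cite[Chapter~7]{brendle}.

\begin{Remark}
\label{remark-conditions}
Taking $Z = e_1 + i e_2$, $W = e_3$ for orthonormal $e_1, e_2, e_3$, we see that $\Pd$ implies $\Ric \geqslant (n-1)\delta$. Conversely, $\Pd$ follows from each of the following conditions.

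(1) $n = 3$ and $\Ric \geqslant 2\delta$. Indeed, for $n = 3$ any plane on which $(\cdot,\cdot)$ is degenerate is spanned by such $Z$ and $W$.

(2) The sum of the two smallest eigenvalues of the curvature operator is at least $2\delta$. Indeed, the real and imaginary parts of $Z \wedge W$ are orthogonal and have equal norms.

(3) $4 K_{\min}(x) - K_{\max}(x) \geqslant 3\delta$ at every point $x$. Then $R - \delta R_1$ is weakly $\frac14$-pinched, hence weakly PIC1~\cite{brendle-schoen}.
\end{Remark}

\begin{Def}
Denote by $\iota_n(\delta)$ the infimum of $\inj M$ over all closed simply connected $n$-manifolds that satisfy $K \leqslant 1$ and $\Pd$.
\end{Def}

Recall Klingenberg's lemma~\cite{klingenberg-even}: if $M$ is closed, $K \leqslant 1$ and $\inj M < \pi$, then there is a closed geodesic of length $2 \inj M$. This geodesic is simple, since there are no shorter geodesic loops. So we need to estimate the length of a simple closed geodesic from below.

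\section{\label{section-plateau}Plateau problem in a warped product}

In Sections~\ref{section-plateau}--\ref{section-filling} we fix a closed simply connected manifold $(M, g)$ that satisfies $\Pd$, a smooth embedded closed curve $\gamma \subset M$ of length $L$, and a number $c \in (0, \sqrt{\delta})$. The assumption $K \leqslant 1$ is not used until Section~\ref{section-filling}.

\subsection{Curvature of the warped product}

Let $y$ be the coordinate on the second factor of $N = M \times \R$. We call it \emph{the height}. Consider the metrics
$$
g_0 = g + dy^2, \qquad G = e^{2f(y)} g_0, \qquad f(y) = \ln \cosh (cy).
$$
Notice that $f' = c \tanh (cy)$ and $f'' = c^2 - f'^2 > 0$.

\begin{Proposition}
\label{prop-curvature}
If $Z, W$ span an isotropic plane in $TN \otimes \CC$ and $(Z, \bar W) = 0$, then
$$
R_G(Z, W, \bar Z, \bar W) \geqslant \frac{\delta - c^2}{2}\, |Z|_{g_0}^2\, |W|_G^2.
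$$
\end{Proposition}

\begin{proof}
We can assume that $|Z|_{g_0} = |W|_{g_0} = 1$. Write $Z = Z' + a\, \partial_y$, $W = W' + b\, \partial_y$, where $Z', W'$ are tangent to $M$, and put $q = |a|^2 + |b|^2$. The vectors $Z, W, \bar Z, \bar W$ are orthonormal for the Hermitian product defined by $g_0$. Hence the Bessel inequality for $\partial_y$ gives $2q \leqslant 1$.

Since the plane is isotropic, we have $(Z',Z') = -a^2$, $(W',W') = -b^2$, $(Z',W') = -ab$. So $\Pd$ applies to $Z', W'$, and
$$
R_{g_0}(Z,W,\bar Z,\bar W) \geqslant \delta\, |Z' \wedge W'|^2 = \delta (1 - q).
$$
Put $Q = \nabla^2 f - df \otimes df + \frac12 |df|^2 g_0$. By the formula for a conformal change of a metric,
\begin{multline*}
e^{-2f} R_G(Z,W,\bar Z,\bar W) = R_{g_0}(Z,W,\bar Z,\bar W) - Q(Z, \bar Z) - Q(W, \bar W) \\
\geqslant \delta(1-q) - (f'' - f'^2) q - f'^2 = (\delta - c^2)(1-q) + f''(1 - 2q) \geqslant \frac{\delta - c^2}{2}.
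\end{multline*}
It remains to notice that $|W|_G^2 = e^{2f}$.
\end{proof}

\subsection{The minimal disk and its flux}

In the coordinate $r = \sinh(cy)/c$ we have $G = dr^2 + (1 + c^2 r^2) g$. Thus $(N, G)$ is complete, and it has bounded curvature and positive injectivity radius.

In such a manifold any smooth contractible Jordan curve bounds a disk of least area (C.~B.~Morrey~\cite{morrey}). This disk is given by a weakly conformal harmonic map of the closed unit disk $\bar D \subset \CC$, which takes $\partial D$ homeomorphically onto the curve. The map is smooth on $\bar D$ and has finitely many branch points there (E.~Heinz and S.~Hildebrandt~\cite{heinz-hildebrandt}).

For $H > 0$ let $u = (v, y) : \bar D \rightarrow M \times \R$ be a disk of least $G$-area with the boundary $\gamma \times \{H\}$. In a conformal coordinate $z$ we define $\lambda \geqslant 0$ by
$$
u^* g_0 = \lambda^2 |dz|^2.
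$$
Gradients and Laplacians of functions on $D$, and integrals over subsets of $D$, refer to the flat metric $|dz|^2$. Clearly, $|\nabla y| \leqslant \lambda$. The $y$-component of the harmonic map equation is $\operatorname{div}(e^{2f} \nabla y) = 2 f' e^{2f} \lambda^2$, i.e.,
\begin{equation}
\label{eq-height}
\Delta y = 2c \tanh(cy) \left( \lambda^2 - |\nabla y|^2 \right).
\end{equation}

\begin{Def}
\emph{The flux} of a set $\Omega \subset D$ is $\nu(\Omega) = \int_{\Omega} \Delta y$. We denote $\Omega_h = \{ z \in D \ | \ y(z) < h \}$.
\end{Def}

\begin{Proposition}
\label{prop-flux}
$(1)$ The function $y$ is subharmonic, and $0 \leqslant y < H$ in $D$.\\
$(2)$ If $h < H$ is a regular value of $y$, then $\bar\Omega_h$ is a finite union of disjoint smooth closed disks, and
$$
\int_{\partial \Omega_h} |\nabla y| = \nu(\Omega_h) \leqslant \nu(D) \leqslant L.
$$
$(3)$ There exists $\nu_0 = \nu_0(M, c) > 0$ with the following property. If $h \leqslant H$ and $\Omega$ is a component of $\Omega_h$ with $\min_{\Omega} y \leqslant h - 3$, then $\nu(\Omega) \geqslant \nu_0$.
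\end{Proposition}

\begin{proof}
(1) By~\eqref{eq-height} the function $y$ is superharmonic on the set $\{y < 0\}$, and it vanishes on the boundary of this set. So this set is empty, and $y$ is subharmonic. If $y = H$ at an interior point, then $y \equiv H$, and~\eqref{eq-height} gives $\lambda \equiv 0$, a contradiction.

(2) The components of $\Omega_h$ are simply connected by the maximum principle. The equality is the divergence theorem. Finally, $\nu(D) \leqslant \int_{\partial D} |\nabla y| \leqslant \int_{\partial D} \lambda = L$.

(3) Put $\Omega' = \Omega \cap \{ y > h - 2 \}$. By the coarea formula and the divergence theorem, $\int_{\Omega'} |\nabla y|^2 \leqslant 2 \nu(\Omega)$. Since $y > 1$ on $\Omega'$, equation~\eqref{eq-height} gives
\begin{equation}
\label{eq-area-flux}
\int_{\Omega'} \lambda^2 \leqslant \left( 2 + \frac{1}{2c \tanh c} \right) \nu(\Omega).
\end{equation}
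The mean curvature vector of $u$ in the metric $g_0$ has norm at most $2c$. Embed $M$ isometrically into $\R^m$. Then $u|_{\Omega'}$ is a branched surface in $\R^{m+1}$ whose mean curvature is bounded in terms of $M$ and $c$. It passes through a point of height $h-1$, and it has no boundary in the open unit ball centered at this point. By the monotonicity formula~\cite[\S 17]{simon}, the left side of~\eqref{eq-area-flux} is at least a positive constant depending only on $M$ and $c$.
\end{proof}

\section{\label{section-height}Height of the minimal disk}

\begin{Proposition}
\label{prop-height}
We have $\min_D y \rightarrow \infty$ as $H \rightarrow \infty$.
\end{Proposition}

The proof is based on three lemmas. They show that otherwise the disk contains a long, almost vertical cylinder, and that such a cylinder makes it unstable.

\subsection{Holomorphic isotropic variations}

The tangent plane of $u$ extends smoothly over the interior branch points. Hence the normal bundle $E$ of $u$ in $(N, G)$ is a smooth bundle over $D$ of rank $n - 1 \geqslant 2$. The operator $\nabla^{\perp}_{\bar z}$ defines a holomorphic structure on $E \otimes \CC$, and the bilinear form $(\cdot, \cdot)$ is holomorphic. Norms and products of sections are taken in the metric $G$.

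\begin{Lemma}
\label{lemma-sections}
Let $D' = \{|z| \leqslant r\}$, $r < 1$. There exist holomorphic isotropic sections $s_+$, $s_-$ of $E \otimes \CC$ over $D'$, smooth up to the boundary, such that $(s_+, s_-) = 1$ on $D'$ and $|s_{\pm}| = 1$ on $\partial D'$.
\end{Lemma}

\begin{proof}
A holomorphic principal $\SO_{n-1}(\CC)$-bundle over $D$ is trivial~\cite{grauert}. So $E \otimes \CC$ has a holomorphic frame $\sigma$ which is orthonormal for the bilinear form. On $\partial D'$ write $\sigma = e X$, where $e$ is a real orthonormal frame and $X$ is a loop of complex orthogonal matrices.

Any smooth loop of invertible matrices has a unique factorization $X = U B$, where $U$ is a based loop of unitary matrices, and $B$ is the boundary value of a holomorphic map from the disk to invertible matrices~\cite[Theorem~8.1.1]{pressley-segal}. The automorphism $X \mapsto (X^T)^{-1}$ preserves both classes of loops and fixes our $X$. By uniqueness, $U$ and $B$ are orthogonal, and therefore $U$ is real.

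The frame $\sigma B^{-1} = (s_1, \dots, s_{n-1})$ is holomorphic and orthonormal for the bilinear form. On $\partial D'$ it is equal to the real frame $eU$. Take $s_{\pm} = (s_1 \pm i s_2)/\sqrt{2}$.
\end{proof}

\begin{Lemma}
\label{lemma-stability}
Let $s$ be a holomorphic isotropic section of $E \otimes \CC$, smooth on $D'$. Let $\chi$ be a real Lipschitz function on $D'$ that vanishes on $\partial D'$. Then
\begin{equation}
\label{eq-stability}
(\delta - c^2) \int_{D'} \chi^2 |s|^2 \lambda^2 \leqslant \int_{D'} |\nabla \chi|^2 |s|^2.
\end{equation}
\end{Lemma}

\begin{proof}
Let $W$ be a section of $E \otimes \CC$ with compact support that does not contain branch points. The sum of the second variations of area along $\operatorname{Re} W$ and $\operatorname{Im} W$ is equal to
$$
4 \int \left( |\nabla^{\perp}_{\bar z} W|^2 - |(\nabla_z W)^{\top}|^2 - R_G(u_z, W, u_{\bar z}, \bar W) \right),
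$$
where $\top$ is the tangential component~\cite{micallef-wolfson, fraser-tori}. Since $u$ minimizes area, we get
$$
\int R_G(u_z, W, u_{\bar z}, \bar W) \leqslant \int |\nabla^{\perp}_{\bar z} W|^2.
$$
A finite set has zero capacity, so by approximation this inequality holds for $W = \chi s$.

We have $|\nabla^{\perp}_{\bar z} (\chi s)|^2 = \frac14 |\nabla \chi|^2 |s|^2$. Since $u$ is conformal and $s$ is normal, the span of $u_z$ and $s$ is isotropic and $(u_z, \bar s) = 0$. Now~\eqref{eq-stability} follows from Proposition~\ref{prop-curvature} and $|u_z|_{g_0}^2 = \frac12 \lambda^2$.
\end{proof}

\subsection{A long vertical cylinder}

\begin{Lemma}
\label{lemma-cylinder}
Let $u_j = (v_j, y_j)$ be disks of least area for heights $H_j \rightarrow \infty$. Assume that the numbers $y_j(0) = \min_D y_j$ are bounded. Then, for a subsequence, there exist $\alpha > 0$ and radii $r_j \rightarrow 0$ with the following property. In the conformal coordinates $(t, \theta)$ defined by $z = r_j e^{t + i\theta}$, the factor $\lambda_j$ tends to $\alpha$ and the curvature of the normal bundle tends to zero, uniformly on compact subsets of $\R \times S^1$.
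\end{Lemma}

\begin{proof}
In steps 1--3 we use the coordinates $z = e^{t + i\theta}$, $t \leqslant 0$. Let $m_j(t)$ be the mean value of $y_j$ on the circle $\{t\} \times S^1$. By the divergence theorem
\begin{equation}
\label{eq-mean}
0 \leqslant m_j'(t) = \frac{1}{2\pi} \nu_j(\{ |z| < e^t \}) \leqslant \frac{L}{2\pi}.
\end{equation}

1. The gradient of the Green function of $D$ with the pole $w$ is at most $\frac{1}{\pi |z - w|}$. The function $H_j - y_j$ is the Green potential of a measure of mass at most $L$. So, in the coordinate $z$, we have $\int_{|z| < r} |\nabla y_j| \leqslant 2Lr$. In the coordinates $(t, \theta)$ this gives
$$
\int_{[t, t+1] \times S^1} |\nabla y_j| \leqslant 2eL < 6L, \qquad t \leqslant -1.
$$
Hence every unit segment of the half-line $t \leqslant 0$ contains a number $t_*$ such that $|y_j - m_j(t_*)| \leqslant 6L$ on the circle $\{t_*\} \times S^1$.

2. Choose $t_j$ with $m_j(t_j) = H_j/2$. By~\eqref{eq-mean} we have $|t_j| \geqslant \pi H_j / L \rightarrow \infty$. Divide $[t_j, 0]$ into $\lfloor \sqrt{|t_j|} \rfloor$ equal segments, and let $I_j$ be the one with the least flux. Then
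$$
|I_j| \rightarrow \infty, \qquad \nu_j(I_j \times S^1) \rightarrow 0, \qquad m_j \geqslant H_j/2 \ \text{ on } I_j.
$$
We claim that for large $j$
\begin{equation}
\label{eq-oscillation}
|y_j(t, \theta) - m_j(t)| \leqslant 7L + 3 \quad \text{if} \quad [t-1, t+1] \subset I_j.
\end{equation}
By step 1 and~\eqref{eq-mean}, there are $t_- \in [t-1, t]$ and $t_+ \in [t, t+1]$ such that $|y_j - m_j(t)| \leqslant 7L$ on the circles $\{t_{\pm}\} \times S^1$. The upper bound for $y_j(t, \theta)$ follows from the maximum principle. If the lower bound fails, put $h = y_j(t, \theta) + 3$. The component of $\Omega_h$ that contains $(t, \theta)$ does not meet these two circles, so it lies in $I_j \times S^1$. By Proposition~\ref{prop-flux}(3) its flux is at least $\nu_0$, a contradiction.

3. Let $t_j^0$ be the midpoint of $I_j$ and $r_j = e^{t_j^0}$. By~\eqref{eq-oscillation} the height tends to infinity on the circle $|z| = r_j$. Thus, for large $j$, the component of $\{ y_j < y_j(0) + 3 \}$ that contains $0$ lies inside this circle. From Proposition~\ref{prop-flux}(3) and~\eqref{eq-mean} we get
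\begin{equation}
\label{eq-slope}
m_j'(t_j^0) \geqslant \frac{\nu_0}{2\pi}.
\end{equation}

4. Now shift $t$ so that $t_j^0 = 0$, and consider the maps $\tilde u_j = (v_j, y_j - m_j(0))$. They are weakly conformal and harmonic for the metrics
$$
\frac{\cosh^2 (c(y + m_j(0)))}{\cosh^2 (c\, m_j(0))}\, g_0,
$$
which converge smoothly on compact sets to the cone metric $e^{2cy} g_0$. Let $C$ be a compact subset of $\R \times S^1$. By~\eqref{eq-mean} and~\eqref{eq-oscillation} the sets $\tilde u_j(C)$ lie in a fixed compact set. By~\eqref{eq-height} and step 2,
\begin{equation}
\label{eq-vertical}
\int_C \left( \lambda_j^2 - |\nabla y_j|^2 \right) \rightarrow 0.
\end{equation}

Let us show that $\lambda_j$ is bounded on compact sets. Otherwise, take a compact cylinder $C$ on which the maximum of $\lambda_j \cdot \operatorname{dist}(\cdot, \partial C)$ is unbounded, and rescale the coordinates at a point of this maximum. For a subsequence we get harmonic maps of larger and larger disks with $\lambda \leqslant 2$ and $\lambda(0) = 1$. By elliptic estimates, a further subsequence converges smoothly to a map of the plane with bounded height and $\lambda(0) = 1$. The integral in~\eqref{eq-vertical} is conformally invariant, so the limit has $\lambda = |\nabla y|$. By~\eqref{eq-height} its height is harmonic, hence constant. Then $\lambda \equiv 0$, a contradiction.

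Consequently, a subsequence of $\tilde u_j$ converges smoothly on compact sets to a weakly conformal map $(v, y)$ of $\R \times S^1$, with $\lambda = |\nabla y|$ and $\Delta y = 0$. The mean value of $y$ on the circles is a linear function $\alpha t$, and $\alpha > 0$ by~\eqref{eq-slope}. By~\eqref{eq-oscillation} the harmonic function $y - \alpha t$ is bounded, so $y = \alpha t$ and $\lambda = \alpha$. From $|v_t|^2 + \alpha^2 = \lambda^2$ we obtain $v_t = 0$.

So the limit is the immersion $(v(\theta), \alpha t)$. In the metric $g_0$ its normal bundle and normal connection are pulled back from the circle, hence the normal curvature is zero. The normal curvature is conformally invariant, and this completes the proof.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop-height}]
Assume the contrary. After conformal changes of the parameter we get a sequence as in Lemma~\ref{lemma-cylinder}. Fix $T$ such that
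\begin{equation}
\label{eq-choice-T}
(\delta - c^2)\, \alpha^2 T^2 > 8.
\end{equation}
For large $j$ take the sections $s_{\pm}$ of Lemma~\ref{lemma-sections} on the disk $D' = \{ |z| \leqslant r_j \}$. In the coordinates of Lemma~\ref{lemma-cylinder} put
$$
p(t) = \int_0^{2\pi} \left( |s_+|^2 + |s_-|^2 \right) d\theta, \qquad t \leqslant 0.
$$
Since $|s_+|\,|s_-| \geqslant |(s_+, s_-)| = 1$, we have $p(t) \geqslant 4\pi = p(0)$.

For a holomorphic section $s$ and $w = t + i\theta$ there is the identity
$$
\Delta |s|^2 = 4 |\nabla^{\perp}_w s|^2 + 4 \left( [\nabla^{\perp}_{\bar w}, \nabla^{\perp}_w] s, \bar s \right).
$$
So, by Lemma~\ref{lemma-cylinder}, for large $j$ we have $p'' \geqslant -p/T^2$ and $\lambda_j^2 \geqslant \alpha^2/2$ when $-2T \leqslant t < 0$. Let $t \in [-2T, 0]$, and let $P$ be the maximum of $p$ on $[t, 0]$. Then
$$
P \leqslant \max(p(t), p(0)) + \frac{P}{T^2} \cdot \frac{(2T)^2}{8} = p(t) + \frac{P}{2}.
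$$
This means that
\begin{equation}
\label{eq-almost-monotone}
p(t') \leqslant 2 p(t) \quad \text{for} \quad -2T \leqslant t \leqslant t' \leqslant 0.
\end{equation}

Take $\chi = \min(1, -t/T)$, and add inequalities~\eqref{eq-stability} for $s_+$ and $s_-$. We obtain
$$
(\delta - c^2) \frac{\alpha^2}{2} \int_{-2T}^{-T} p\, dt \leqslant \frac{1}{T^2} \int_{-T}^{0} p\, dt.
$$
By~\eqref{eq-almost-monotone} the left integral is at least $T p(-T)/2$, and the right one is at most $2T p(-T)$. This contradicts~\eqref{eq-choice-T}.
\end{proof}

\section{\label{section-filling}Filling area of the level curves}

From now on we assume that $K \leqslant 1$.

\begin{Def}
\emph{The filling area} $\Fill(\sigma)$ of a smooth loop $\sigma$ in $M$ is the infimum of the areas of Lipschitz disks in $M$ with the boundary $\sigma$.
\end{Def}

We will use the Bol inequality (see~\cite{osserman}): a smooth Riemannian disk with curvature at most $1$, area $A$ and boundary length $\ell$ satisfies $\ell^2 \geqslant A(4\pi - A)$. The next lemma is a standard consequence. We give a proof to take care of branch points.

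\begin{Lemma}
\label{lemma-filling}
$(1)$ If a smooth loop $\sigma$ has length $\ell$, then $\ell^2 \geqslant \Fill(\sigma)(4\pi - \Fill(\sigma))$.\\
$(2)$ If $\sigma$ is a simple closed geodesic of length $\ell < 2\pi$, then $\Fill(\sigma) \geqslant 2\pi + \sqrt{4\pi^2 - \ell^2}$.
\end{Lemma}

\begin{proof}
(1) The length and the filling area are continuous in the $C^1$ topology. Since $n \geqslant 3$, we can assume that $\sigma$ is embedded. Let $\mu^2 |dz|^2$ be the metric induced on a disk of least area in $M$ with the boundary $\sigma$. Outside the branch points the Gauss equation gives $\Delta \ln \mu^2 \geqslant -2\mu^2$. For $\varepsilon > 0$ and $q = \mu^2/(\mu^2 + \varepsilon)$ we get
$$
\Delta \ln (\mu^2 + \varepsilon) = q\, \Delta \ln \mu^2 + q(1-q) |\nabla \ln \mu^2|^2 \geqslant -2(\mu^2 + \varepsilon).
$$
So the smooth metric $(\mu^2 + \varepsilon)|dz|^2$ has curvature at most $1$. Apply the Bol inequality and let $\varepsilon \rightarrow 0$.

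(2) Since $\sigma$ is a geodesic, we have $1 + \partial_r \ln \mu = 0$ on $\partial D$ outside the branch points, where $r = |z|$. Thus the total geodesic curvature of $\partial D$ in the metric $(\mu^2 + \varepsilon)|dz|^2$ is $\int_0^{2\pi} (1 - q)\, d\theta$, and it tends to zero with $\varepsilon$. By the Gauss--Bonnet formula $\Fill(\sigma) \geqslant 2\pi$. It remains to write (1) as $(\Fill(\sigma) - 2\pi)^2 \geqslant 4\pi^2 - \ell^2$.
\end{proof}

\begin{Proposition}
\label{prop-length}
Let $\gamma$ be a simple closed geodesic of length $L = 2\pi l$, $l < 1$, and let $k = \sqrt{1 - l^2}$. Assume that $\min_D y > 0$, and put $b = c \tanh (c \min_D y)$. Then
\begin{equation}
\label{eq-length}
l \geqslant \frac{2b}{1 + b^2} + 2b \left( 1 - \frac{l^2 \artanh k}{k} \right).
\end{equation}
\end{Proposition}

\begin{proof}
1. The projection $v$ of the disk to $M$ has the area element $\lambda \sqrt{\lambda^2 - |\nabla y|^2}$. For $h \in [0, H]$ put
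$$
F(h) = \nu(\Omega_h), \qquad S(h) = \int_{\Omega_h} \lambda \sqrt{\lambda^2 - |\nabla y|^2}.
$$
Almost everywhere on the critical set of $y$ we have $\Delta y = 0$, and then $\lambda = 0$ by~\eqref{eq-height}. So, by the coarea formula, $F$ and $S$ are absolutely continuous.

For a regular value $h \in (\min_D y, H)$ denote
$$
\ell(h) = \int_{\partial \Omega_h} \lambda, \qquad X(h) = \int_{\partial \Omega_h} \frac{\lambda^2 - |\nabla y|^2}{|\nabla y|}.
$$
Here $\ell(h)$ is the total length of the loops $v|_{\partial \Omega_h}$. By Proposition~\ref{prop-flux}(2) we have $F \leqslant \ell$ and $X + F = \int_{\partial \Omega_h} \lambda^2 / |\nabla y|$. Equation~\eqref{eq-height} and the Cauchy--Schwarz inequality give, for almost all $h$,
$$
F' \geqslant 2bX, \qquad S'^2 \leqslant X(X + F), \qquad \ell^2 \leqslant F(X + F).
$$
It follows that
\begin{equation}
\label{eq-flux-growth}
F' \geqslant 2b\, S' \sqrt{\frac{X}{X+F}} \geqslant 2b\, S' \sqrt{1 - \frac{F^2}{\ell^2}}.
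\end{equation}

2. For a regular value $h < H$ let $A(h)$ be the sum of the filling areas of the loops $v|_{\partial \Omega_h}$. In particular, $A(h) = 0$ for $h < \min_D y$. Summing Lemma~\ref{lemma-filling}(1) over these loops, we get
\begin{equation}
\label{eq-bol-sum}
\ell(h)^2 \geqslant A(h) (4\pi - A(h)).
\end{equation}
The components of $\Omega_h$ are disks, and we can replace $v$ on them by almost optimal fillings. Therefore, for regular values $h < h' < H$,
\begin{equation}
\label{eq-filling-growth}
A(h') - A(h) \leqslant S(h') - S(h), \qquad \Fill(\gamma) - A(h) \leqslant S(H) - S(h).
\end{equation}

For $0 < x < 1 + k$ let $\tau(x)$ be the infimum of the regular values $h < H$ with $A(h) \geqslant 2\pi x$. Such values exist by~\eqref{eq-filling-growth}, because $\Fill(\gamma) \geqslant 2\pi(1 + k)$ by Lemma~\ref{lemma-filling}(2). Put
$$
\Phi(x) = \frac{F(\tau(x))}{2\pi}, \qquad \Phi(0) = 0.
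$$
The function $\Phi$ is nondecreasing, and $\Phi \leqslant l$.

Take $0 < x_1 < x_2 < 1 + k$. Let $h_2 = \tau(x_2)$, and let $h_1$ be the supremum of the regular values $h < h_2$ with $A(h) \leqslant 2\pi x_1$. From~\eqref{eq-filling-growth} and the continuity of $S$ we get $S(h_2) - S(h_1) \geqslant 2\pi (x_2 - x_1)$. In particular, $h_1 < h_2$. For regular $h \in (h_1, h_2)$ we have $2\pi x_1 < A(h) < 2\pi x_2$, hence $\tau(x_1) \leqslant h_1$. Integrating~\eqref{eq-flux-growth} over $(h_1, h_2)$ and using~\eqref{eq-bol-sum}, we obtain
$$
\Phi(x_2) - \Phi(x_1) \geqslant 2b\, (x_2 - x_1) \min_{x \in [x_1, x_2]} \left( 1 - \frac{\Phi(x_2)^2}{x(2-x)} \right)_+^{1/2},
$$
where $(\cdot)_+$ is the positive part. Thus, at every point of differentiability of $\Phi$,
\begin{equation}
\label{eq-ode}
\Phi'(x) \geqslant 2b \left( 1 - \frac{\Phi(x)^2}{x(2-x)} \right)_+^{1/2}.
\end{equation}
Since $\Phi$ is nondecreasing, its increment on a segment is at least the integral of $\Phi'$.

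3. Consider the segment $[0, 1]$. Put
$$
\beta = \frac{2b^2}{1 + b^2} < 1, \qquad \Psi(x) = b x (2 - \beta x).
$$
The linear inequality $b^2 (2 - \beta x) \leqslant \beta (2 - x)$ holds at $x = 0$ and $x = 1$, so it holds on the whole segment. This yields
$$
\frac{\Psi^2}{x(2-x)} \leqslant 1 - (1 - \beta x)^2, \qquad
\Psi' = 2b(1 - \beta x) \leqslant 2b \left( 1 - \frac{\Psi^2}{x(2-x)} \right)^{1/2}.
$$
Let $x_0$ be the supremum of $x \in [0,1]$ such that $\Phi(x) \geqslant \Psi(x)$. By monotonicity $\Phi(x_0) \geqslant \Psi(x_0)$. On $(x_0, 1]$ we have $\Phi < \Psi$, so $\Phi' \geqslant \Psi'$ almost everywhere by~\eqref{eq-ode}. Consequently,
$$
\Phi(1) \geqslant \Psi(1) = \frac{2b}{1 + b^2}.
$$

4. On $[1, 1+k)$ we use $\Phi \leqslant l$ in~\eqref{eq-ode} and substitute $x = 1 + w$. We get
$$
l - \Phi(1) \geqslant 2b \int_0^k \sqrt{\frac{k^2 - w^2}{1 - w^2}}\, dw
\geqslant \frac{2b}{k} \int_0^k \frac{k^2 - w^2}{1 - w^2}\, dw
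= 2b \left( 1 - \frac{l^2 \artanh k}{k} \right),
$$
because the expression under the root does not exceed $k^2$.
\end{proof}

\section{\label{section-main}Injectivity radius}

\begin{Theorem}
\label{theorem-main}
Let $M$ be a closed simply connected Riemannian manifold of dimension $n \geqslant 3$ that satisfies $K \leqslant 1$ and $\Pd$.\\
$(1)$ For any $\delta \in (0, 1]$
$$
\inj M \geqslant \frac{2\pi \sqrt{\delta}\, (2 + \delta)}{(1 + \delta)(1 + 2\sqrt{\delta})} \geqslant \frac{4\pi\sqrt{\delta}}{1 + 3\sqrt{\delta}}.
$$
$(2)$ If $\delta \leqslant \frac{1}{64}$, then
$$
\inj M \geqslant 4\pi \sqrt{\delta} \left( 1 - 5\, \delta \ln \frac{1}{\delta} \right).
$$
\end{Theorem}

\begin{proof}
Put $d = \sqrt{\delta}$. The second inequality in (1) is equivalent to $d(1-d)(2+d) \geqslant 0$. All the stated bounds are at most $\pi$; for the first one this is equivalent to $(1-d)^2 \geqslant 0$. So we can assume that $\inj M = \pi l$, $l < 1$.

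By Klingenberg's lemma there is a simple closed geodesic $\gamma$ of length $2\pi l$. Apply Proposition~\ref{prop-length} and let $H \rightarrow \infty$. By Proposition~\ref{prop-height} we have $b \rightarrow c$. Then let $c \rightarrow d$. We obtain
\begin{equation}
\label{eq-final}
l \geqslant \frac{2d}{1 + d^2} + 2d \left( 1 - \frac{l^2 \artanh k}{k} \right), \qquad k = \sqrt{1 - l^2}.
\end{equation}

(1) We have $\artanh k \leqslant \sinh (\artanh k) = k/l$. So~\eqref{eq-final} gives $l \geqslant \frac{2d}{1+d^2} + 2d(1 - l)$, and this is the first inequality.

(2) If $l \geqslant 4d$, there is nothing to prove. Otherwise, by (1), we have $2d \leqslant l < 4d \leqslant \frac12$. Then $k \geqslant \frac{\sqrt{3}}{2}$ and $\artanh k = \ln \frac{1+k}{l} \leqslant \frac12 \ln \frac{1}{\delta}$. From~\eqref{eq-final} and $\ln \frac{1}{\delta} > 4$ we get
$$
\frac{l}{4d} \geqslant 1 - \frac{\delta}{2} - \frac{8}{\sqrt{3}}\, \delta \ln \frac{1}{\delta} \geqslant 1 - 5\, \delta \ln \frac{1}{\delta}.
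$$
\end{proof}

The theorem has a consequence in terms of the sectional curvature only. It is an explicit form of the Klingenberg--Sakai estimate for pointwise pinched manifolds.

\begin{Corollary}
Let $M$ be closed and simply connected, $n \geqslant 3$ and $0 < \kappa \leqslant K \leqslant 1$. Assume that $K_{\max}(x) \leqslant (4 - \varepsilon) K_{\min}(x)$ at every point, where $\varepsilon > 0$. Then
$$
\inj M \geqslant \frac{4\pi \sqrt{\varepsilon\kappa/3}}{1 + \sqrt{3\varepsilon\kappa}}.
$$
\end{Corollary}

\begin{proof}
By Remark~\ref{remark-conditions}(3), condition $\Pd$ holds with $\delta = \varepsilon\kappa/3$.
\end{proof}

\section{\label{section-berger}Extremality of the Berger spheres}

\begin{Theorem}
\label{theorem-sharp}
For any odd $n \geqslant 3$ and any $\delta \in (0, 1]$
$$
\frac{4\pi\sqrt{\delta}}{1 + 3\sqrt{\delta}} \leqslant \iota_n(\delta) \leqslant \frac{4\pi\sqrt{\delta}}{1 + 3\delta}.
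$$
Moreover, uniformly in odd $n$,
$$
\iota_n(\delta) = 4\pi\sqrt{\delta} \left( 1 + O\left( \delta \ln \tfrac{1}{\delta} \right) \right), \qquad \delta \rightarrow 0.
$$
The same is true if $\Pd$ is replaced by the condition that the curvature operator, or the complex sectional curvature, is at least $\delta$.
\end{Theorem}

\begin{proof}
The lower bounds are Theorem~\ref{theorem-main}. Let $n = 2m + 1$, and let $\Pi : S^n \rightarrow \CC P^m$ be the Hopf fibration of the unit sphere. The Berger metric is obtained by multiplying the lengths of the vertical vectors by $\rho \in (0, 1]$. By the O'Neill formulas~\cite[Chapter~9]{besse} its curvature tensor is
$$
R = \rho^2 R_1 + (1 - \rho^2)\, \Pi^* R_{\CC P^m},
$$
where $R_1$ is formed with the Berger metric. The space $\CC P^m$ has nonnegative curvature operator and sectional curvature at most $4$. Hence the curvature operator of the Berger metric is at least $\rho^2$, and $K \leqslant 4 - 3\rho^2$. The fibers are closed geodesics of length $2\pi\rho$.

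Multiply the metric by $4 - 3\rho^2$. Then $K \leqslant 1$, and the curvature operator is at least $\delta = \rho^2/(4 - 3\rho^2)$. This number takes all values in $(0, 1]$. The injectivity radius is at most
$$
\pi \rho \sqrt{4 - 3\rho^2} = \frac{4\pi\sqrt{\delta}}{1 + 3\delta}.
$$
\end{proof}

\begin{Remark}
Since $3(1 + 3\delta) - 2(1 + 3\sqrt{\delta}) = (1 - 3\sqrt{\delta})^2$, the two bounds in Theorem~\ref{theorem-sharp} differ by a factor of at most $\frac32$ for every $\delta$.
\end{Remark}

\section{\label{section-so3}Connection with the left invariant problem \\on $\SO_3$}

\begin{Corollary}
\label{corollary-quotient}
Let a closed manifold $M$ of dimension $n \geqslant 3$ satisfy $K \leqslant 1$ and $\Pd$. Let $m$ be the largest order of an element of $\pi_1(M)$. Then
$$
\inj M \geqslant \frac{1}{m} \cdot \frac{4\pi\sqrt{\delta}}{1 + 3\sqrt{\delta}}.
$$
\end{Corollary}

\begin{proof}
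By the Myers theorem the universal covering $\widetilde{M}$ is closed. We can assume that $\inj M < \pi$. Then $M$ has a closed geodesic of length $2 \inj M$. Traversed at most $m$ times, it lifts to a closed geodesic in $\widetilde{M}$, whose length is at least $2 \inj \widetilde{M}$. It remains to apply Theorem~\ref{theorem-main}.
\end{proof}

In particular, for any metric on $\SO_3$ with $K \leqslant 1$ and $\Ric \geqslant 2\delta$, the cut time of every geodesic is at least
$$
\frac{2\pi\sqrt{\delta}}{1 + 3\sqrt{\delta}}.
$$

Let us compare this with the left invariant metrics of~\cite{podobryaev-sachkov}, which have eigenvalues $I_1 = I_2$ and $I_3$. If $\eta = I_1/I_3 - 1 \geqslant 0$, such a metric is, up to a constant factor, the quotient by $\pm 1$ of the Berger sphere with $\rho^2 = 1/(1 + \eta)$. After the normalization $\max K = 1$ it has $\delta = 1/(1 + 4\eta)$. The rotation around the axis of symmetry loses optimality at the time
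$$
\pi \sqrt{I_3} = \frac{2\pi\sqrt{\delta}}{1 + 3\delta}.
$$
Thus, as $\eta \rightarrow \infty$, these metrics have asymptotically the least injectivity radius among all metrics on $\SO_3$ with $K \leqslant 1$ and $\Ric \geqslant 2\delta$.

\section*{Conclusion}

In odd dimensions we have found $\iota_n(\delta)$ asymptotically as $\delta \rightarrow 0$, and up to the factor $\frac32$ for every $\delta$. We have not found its exact value for a fixed $\delta < 1$. The Berger spheres show that Klingenberg's inequality $\inj M \geqslant \pi$ fails for pinching below $\frac19$. Whether it holds for $\frac19 \leqslant K \leqslant 1$ is not settled here even for $n = 3$, where Theorem~\ref{theorem-main} gives $\inj M \geqslant \frac{19}{25}\pi$.

\end{document}
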